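\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}

\newcommand\MA{\mathrm{MA}}
\newcommand\Had{\mathrm{Had}}
\newcommand\vol{\mathrm{vol}}
\newcommand\dist{\mathrm{dist}}
\newcommand\bbr{\mathbb{R}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cP{\mathcal{P}}
\newcommand\eps{\varepsilon}
\newcommand\bsni{\bigskip\noindent}

\title{The building structure of the space of K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the maximal flats in the space of bounded K\"ahler potentials behave as the apartments of a Euclidean building. Any two potentials lie in one of them. Each is an infinite-dimensional convex set of functions on a probability space, on which every Darvas distance $d_p$ is the $L^p$ distance. Changes of chart preserve the measure, and there are retractions centred at every point. The same holds in any big class. On an ample line bundle $L$, continuous metrics share an apartment exactly when they are asymptotically diagonal in common bases of $H^0(X,kL)$. As applications, we answer in the negative a question of Reboulet and Witt Nystr\"om on the flats defined by filtrations, and show that the convex functions on an Okounkov body need not embed isometrically in the space of metrics.
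\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction.}

Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n\geq1$. The bounded $\omega$-psh functions form a geodesic metric space for the Mabuchi distance $d_2$, and more generally for the distances $d_p$ of Darvas \cite{mabuchi,chen,darvas}. If $\omega$ represents an ample line bundle $L$, this space is a limit of the spaces of Hermitian norms on $H^0(X,kL)$ \cite{chensun,berndtsson}. The geometry of those spaces is organised by their \textit{apartments}, the maximal flats obtained by fixing an orthogonal basis. Following suggestions of Donaldson \cite{donaldson} and Codogni \cite{codogni}, one expects a building structure to survive in the limit.

The flats known so far come from explicit constructions. A toric manifold has one modelled on the convex functions on its polytope. To a continuous positive metric $\phi$ on $L$ and a bounded graded filtration $\cF$ of the section ring, Reboulet and Witt Nystr\"om \cite{rwn} attach a flat cone $\{\phi^f\}$, indexed by the bounded convex decreasing functions $f$ on the support of the Duistermaat--Heckman measure of $\cF$. We call these \textit{filtration cones}. Darvas and McCleerey \cite{dm} obtain complete $n$-dimensional flats from $n+1$ sections without common zero, and Reboulet \cite{reboulet} uses finite maps to toric varieties to produce flats in the space of filtrations. It is asked in \cite{rwn} whether any two continuous positive metrics lie in a common filtration cone, which would provide the expected building, and whether the theory extends to K\"ahler and big classes.

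We proceed in the opposite direction, and determine the structure of an \textit{arbitrary} flat. Let $\cP$ be the space of bounded $\omega$-psh functions or, more generally, the space of potentials with minimal singularities in a big class on $X$. A \textit{flat} is a nonempty subset of $(\cP,d_2)$ isometric to a convex subset of a Hilbert space. An \textit{apartment} is a maximal flat.

\bsni\textbf{Main Theorem.} \textit{Every flat of $\cP$ is contained in an apartment, and the following hold.}
\begin{enumerate}
\item \textit{Any two potentials lie in a common apartment.}
\item \textit{Every apartment is infinite-dimensional, and is stable under geodesics, addition of constants and rooftop envelopes. It has a chart: a bijection $u\mapsto\hat u$ onto a convex subset of $L^\infty(Y,\mu)$, for a probability space $(Y,\mu)$, which takes geodesics to segments and envelopes to minima, and satisfies}
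$$d_p(u,v)=\|\hat u-\hat v\|_{L^p(\mu)}\quad\textit{for all }p\in[1,\infty).$$
\item \textit{On the intersection of two apartments, their charts differ by a translation and a measure-preserving isomorphism of the measure algebras generated.}
\item \textit{If $A$ is an apartment and $u\in A$, some chart of $A$ extends to a map $\cP\to L^\infty(Y,\mu)$ which, for every $p$, is $1$-Lipschitz from $d_p$ to $L^p$ and preserves distances to $u$.}
\end{enumerate}

\bsni\textit{Remark 1.} These are the axioms on charts, pairs of points and retractions of a Euclidean building \cite{parreau}, with measure-preserving transformations in the role of the Weyl group. Since geodesics in $\cP$ cannot always be prolonged, apartments are only convex parts of the model space, and the retractions take values in the whole model space. We make no claim about the axiom on sectors at infinity, which already fails for Hermitian norms.

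\bsni\textit{Remark 2.} In particular, every geodesic spans an explicit flat, modelled on concave functions of one variable (Proposition \ref{prop_geodesic}). For rays this extends the main theorem of \cite{rwn} to non-algebraic rays and to all big classes.

\bigskip In the polarised case, the apartments are the limits of the finite-dimensional ones.

\bsni\textbf{Theorem B (\ref{thm_quant}).} \textit{A set of continuous positive metrics on an ample line bundle $L$ lies in an apartment if and only if there are bases of the spaces $H^0(X,kL)$ that are asymptotically orthogonal for all of them.}

\bigskip The Main Theorem also lets us test the two models proposed for apartments. The first is that of filtration cones.

\bsni\textbf{Theorem C (\ref{thm_question}).} \textit{Let $\phi_0$ be a smooth, strictly positive metric on an ample line bundle. The smooth, strictly positive metrics that share no filtration cone with $\phi_0$ are uniformly dense among continuous positive metrics.}

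\bigskip The question of \cite{rwn} thus has a negative answer on every polarised manifold, although the conclusion it was meant to give is true. The second model is the set of bounded convex functions on the Okounkov body. The problem of embedding it isometrically is raised in \cite{reboulet} for filtrations, and its counterpart for metrics is attributed there to Witt Nystr\"om. We treat the latter.

\bsni\textbf{Theorem D (\ref{thm_body}, \ref{ex_pentagon}).} \textit{Let $\Delta\subset\bbr^n$ be a convex body. If the bounded convex functions on $\Delta$ embed in the bounded $\omega$-psh functions, isometrically for all $p$, then the Minkowski summands of $\Delta$ span, modulo translations, a space of dimension at most $h^{1,1}(X)$. This condition fails for an Okounkov body of an ample line bundle on the blow-up of $\mathbb{P}^2$ at a point.}

\bsni\textbf{Ideas for the proof.} In a transcendental class there are no sections to diagonalise. We replace bases by maps $\rho:\cP\to L^\infty(Y,\mu)$ that preserve the order, constants and the Monge--Amp\`ere energy. We call them \textit{Chebyshev maps}, since Witt Nystr\"om's Chebyshev transform \cite{wn} has these properties up to sign. They are $1$-Lipschitz for every $d_p$. The transform of \cite{wn} need not be affine along geodesics \cite{jr}, but we show that each flat is embedded isometrically by \textit{some} Chebyshev map.

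There are two steps. First, an inclusion--exclusion argument shows that a Chebyshev map which is isometric on a set remains so on its hull under geodesics and envelopes. Second, from a fine chain of potentials in this hull we build a new Chebyshev map, which in addition preserves all distances to a chosen point. Alternating the two steps, we absorb the points of a flat one at a time.

Both steps rest on the supermodularity of the energy. Chains are used in this way in the greedy algorithm of Edmonds \cite{edmonds}. The order-theoretic viewpoint is close to that of Hirai \cite{hirai1,hirai2}, who describes discrete affine buildings of type $A$, and valuated matroids, by modular and semimodular lattices of finite local rank.

\bsni\textbf{Structure of the paper.} The first section collects what we need about the energy and introduces Chebyshev maps. The second proves the Main Theorem, and the third proves Theorem B. The fourth contains Theorems C and D, and ends with open questions.

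\section{Energy and spectral measures.}

\subsection{The space of potentials.}

Let $\theta$ be a smooth closed real $(1,1)$-form with big class, and $\cP$ the set of $\theta$-psh functions with minimal singularities. We write $u\wedge v$ for the \textit{rooftop envelope}, the largest $\theta$-psh function below $u$ and $v$. Let $\MA(u)$ be the non-pluripolar Monge--Amp\`ere measure, divided by the volume of the class, and let $E$ be its primitive, the Monge--Amp\`ere energy \cite{begz}. It is increasing and concave, so that
\begin{equation}\label{eq_concave}
E(v)\leq E(u)+\int_X(v-u)\,\MA(u).
\end{equation}
The \textit{geodesic} $(u_t)_{t\in[0,1]}$ from $u_0$ to $u_1$ is the upper envelope of the subgeodesics lying below these endpoints. The energy is affine along geodesics \cite[Theorem 3.12]{ddl1}, and $E(u)+E(v)-2E(u\wedge v)$ is a distance on $\cP$ \cite{darvas,ddl2}. We use these facts in the following form:
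\begin{itemize}
\item[(E1)] $E$ is increasing, and $E(u+c)=E(u)+c$ for $c\in\bbr$;
\item[(E2)] if $u,v\leq w$, then $E(u)+E(v)\leq E(w)+E(u\wedge v)$;
\item[(E3)] $E(u_t)=(1-t)E(u_0)+tE(u_1)$, and $(u_0-tr)\wedge(u_1+(1-t)r)\leq u_t$ for all $r\in\bbr$;
\item[(E4)] if $u\leq v$ and $E(u)=E(v)$, then $u=v$.
\end{itemize}
Here (E2) is the triangle inequality through $w$. For the inequality in (E3), call $q$ its left-hand side, and note that $s\mapsto q+(t-s)r$ is a subgeodesic below the endpoints.

\begin{definition}
An \textit{energy space} is an ordered set $\cB$ with finite infima $\wedge$, an action $u\mapsto u+c$ of $\bbr$ by order automorphisms, and a function $E:\cB\to\bbr$ satisfying (E1) and (E2). We require that $u\leq u+c$ for $c\geq0$, and that
$$\|u-v\|:=\inf\{c\geq0:\ u-c\leq v\leq u+c\}$$
be finite for all $u,v$.
\end{definition}

Besides $\cP$, we will meet an energy space made of sequences of norms in Section \ref{sect_quant}.

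\subsection{Spectral measures.}\label{subsect_spectral}

Let $u,v$ belong to an energy space, and set $e(\tau)=E(u\wedge(v-\tau))$. This function is $1$-Lipschitz. For $h>0$, applying (E2) to $u\wedge(v-\tau-h)$ and $(u-h)\wedge(v-\tau)$, which lie below $u\wedge(v-\tau)$, gives $e(\tau+h)+e(\tau-h)\leq2e(\tau)$. So $e$ is concave. It equals $E(u)$ for $\tau\ll0$ and $E(v)-\tau$ for $\tau\gg0$. Hence $\sigma(u,v):=-e''$ is a compactly supported probability measure with mean $E(v)-E(u)$, and
\begin{equation}\label{eq_sigma}
E(u\wedge(v-\tau))=E(u)-\int(\tau-x)_+\,d\sigma(u,v)(x).
\end{equation}
We call it the \textit{spectral measure}, and set
\begin{equation}\label{eq_dp}
d_p(u,v)^p=\int|x|^p\,d\sigma(u,v).
\end{equation}

In a K\"ahler class this is Darvas' distance. Indeed, if $u,v$ are smooth K\"ahler potentials, his distance is the $L^p(\MA(u))$ norm of the initial velocity $\dot u_0$ of the geodesic, and for $p=1$ it equals $E(u)+E(v)-2E(u\wedge v)$ \cite{darvas}. Applying this to all pairs $(u,v-\tau)$ shows that $\sigma(u,v)=(\dot u_0)_*\MA(u)$, the measure studied by Berndtsson \cite{berndtsson}. Both sides of \eqref{eq_dp} are then continuous along decreasing sequences. In a big class we take \eqref{eq_dp} as the definition; it is a distance by Corollary \ref{coro_two}.

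\subsection{Chebyshev maps.}

\begin{definition}
A \textit{Chebyshev map} on an energy space $\cB$ is an increasing map $\rho:\cB\to L^\infty(Y,\mu)$, where $(Y,\mu)$ is a probability space, such that $\rho(u+c)=\rho(u)+c$ and $\int\rho(u)\,d\mu=E(u)$.
\end{definition}

Since $\rho(u_1\wedge\dots\wedge u_m)\leq\min_i\rho(u_i)$, the \textit{defect}
$$\delta(u_1,\dots,u_m):=\int\min_i\rho(u_i)\,d\mu-E(u_1\wedge\dots\wedge u_m)$$
is nonnegative, and vanishes exactly when $\rho$ takes this envelope to the minimum. On a compact interval, a convex function $\chi$ is an affine function plus $\int(\tau-x)_+\,\chi''(d\tau)$. So \eqref{eq_sigma} gives, for convex $\chi:\bbr\to\bbr$,
\begin{equation}\label{eq_major}
\int\chi\,d\sigma(u,v)-\int\chi(\rho(v)-\rho(u))\,d\mu=\int\delta(u,v-\tau)\,\chi''(d\tau)\geq0.
\end{equation}
In particular $\|\rho(u)-\rho(v)\|_{L^p}\leq d_p(u,v)$, and the following are equivalent:
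\begin{enumerate}
\item $\delta(u,v-\tau)=0$ for all $\tau\in\bbr$;
\item $\rho(v)-\rho(u)$ has law $\sigma(u,v)$;
\item $\|\rho(u)-\rho(v)\|_{L^2}=d_2(u,v)$.
\end{enumerate}
We say that $\rho$ is \textit{exact} on a set $S$ if they hold for all $u,v\in S$.

Two maps from a set $S$ to $L^\infty$ spaces of probability measures are \textit{equivalent} if every finite family of differences $\rho(v_i)-\rho(u_i)$ has the same joint law for both. A net of maps \textit{converges} if these joint laws converge weakly.

\begin{lemma}\label{lem_compact}
Let $\rho_\alpha:\cB\to L^\infty(Y_\alpha,\mu_\alpha)$ be a net of increasing maps commuting with constants, with $\int(\rho_\alpha(v)-\rho_\alpha(u))\,d\mu_\alpha\to E(v)-E(u)$ for all $u,v$. Then a subnet converges to a Chebyshev map. In particular, if each finite subset of $S$ admits an exact Chebyshev map, then so does $S$.
\end{lemma}
\begin{proof}
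Fix $o\in\cB$ and replace $\rho_\alpha$ by $\rho_\alpha-\rho_\alpha(o)+E(o)$. Then $|\rho_\alpha(u)-E(o)|\leq\|u-o\|$, so the joint laws of $(\rho_\alpha(u_1),\dots,\rho_\alpha(u_m))$ are supported in a fixed compact set. By Tychonoff's theorem they converge along a subnet, for all finite families at once. By Kolmogorov's theorem the limits are the marginals of a probability measure on $\bbr^\cB$. Let $\rho(u)$ be the coordinate of index $u$. Each defining property of a Chebyshev map involves finitely many coordinates and passes to the limit. The same is true of exactness on a pair.
\end{proof}

\section{Apartments.}

\subsection{From pairs to triples.}

\begin{lemma}\label{lem_key}
Let $\rho$ be a Chebyshev map on $\cP$, exact on $\{w,u_0,u_1\}$, and let $t\in(0,1)$. Then $\rho(u_t)=(1-t)\rho(u_0)+t\rho(u_1)$, and $\rho$ is exact on $\{w,u_t\}$ and on $\{w,u_0\wedge u_1\}$.
\end{lemma}
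\begin{proof}
By (E3) and exactness, $\rho(u_t)\geq\min(\rho(u_0)-tr,\rho(u_1)+(1-t)r)$. The supremum over rational $r$ gives $\rho(u_t)\geq(1-t)\rho(u_0)+t\rho(u_1)$. Both sides have the same integral, so they are equal.

Now set
$$D(\tau,r)=\delta\big(w,\ u_0-\tau-tr,\ u_1-\tau+(1-t)r\big),\qquad R(\tau)=\int_\bbr D(\tau,r)\,dr.$$
The function $D$ is continuous and nonnegative. If $|\tau|+|r|$ is large, one of the three potentials lies above another and can be dropped, which leaves an exact pair. So $D$ has compact support.

Fix $\tau,r\in\bbr$ and $h>0$. For $j\in\mathbb{Z}$ put $x_j=u_0-\tau-t(r+jh)$, $y_j=u_1-\tau+(1-t)(r+jh)$, and
$$p_j=w\wedge x_j\wedge y_j,\qquad q_j=w\wedge x_j\wedge y_{j-1},\qquad z_j=w\wedge(u_t-\tau)\wedge y_j.$$
By (E3), $x_j\wedge y_j\leq u_t-\tau$. Hence $p_j$ and $z_{j-1}$ lie below $z_j$, and $p_j\wedge z_{j-1}=q_j$. By (E2),
\begin{equation}\label{eq_stair}
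E(p_j)-E(q_j)\leq E(z_j)-E(z_{j-1}).
\end{equation}

Let $\bar p_j,\bar q_j,\bar z_j$ be the minima of the images under $\rho$ of the corresponding three potentials. We compare $\bar p_j-\bar q_j$ with $\bar z_j-\bar z_{j-1}$ at a point of $Y$, writing
$$c=\rho(u_t)-\tau=(1-t)\rho(x_j)+t\rho(y_j).$$
If $\rho(y_j)\leq c$, then $\rho(x_j)\geq c$, and both differences equal $\min(\rho(w),\rho(y_j))-\min(\rho(w),\rho(y_{j-1}))$. If $\rho(y_{j-1})\geq c$, then $\rho(x_j)\leq c$, and both vanish. At most one index $j$ remains, and for it both lie in $[0,h]$. Therefore
\begin{equation}\label{eq_stair2}
\sum_j\big[(\bar z_j-\bar z_{j-1})-(\bar p_j-\bar q_j)\big]\leq h.
\end{equation}

The triple defining $z_j$ has defect $0$ for $j\ll0$, and $\delta(w,u_t-\tau)$ for $j\gg0$. Sum \eqref{eq_stair} over a large range of $j$, and write each energy as an integral minus a defect. With \eqref{eq_stair2} we obtain
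$$\delta(w,u_t-\tau)+\sum_j\Big[D\big(\tau+t(1-t)h,\ r+jh-(1-t)h\big)-D(\tau,r+jh)\Big]\leq h.$$
Integrating over $r\in[0,h]$ yields
\begin{equation}\label{eq_radon}
h\,\delta(w,u_t-\tau)+R(\tau+t(1-t)h)-R(\tau)\leq h^2.
\end{equation}
Dividing an interval into $k$ equal steps, we see that $R$ increases across it by at most $O(1/k)$. So $R$ is nonincreasing. It is nonnegative with compact support, hence zero, and $D=0$. As $\rho(u_0\wedge u_1)=\min(\rho(u_0),\rho(u_1))$, the vanishing of $D(\tau,0)$ is exactness on $\{w,u_0\wedge u_1\}$. Finally \eqref{eq_radon} now gives $\delta(w,u_t-\tau)\leq h$ for every $h>0$.
\end{proof}

\begin{definition}
Let $A$ be a nonempty subset of an energy space, stable under $\wedge$ and constants. A \textit{chart} on $A$ is an injective map $a\mapsto\hat a\in L^\infty(Y,\mu)$ with convex image, such that
$$\widehat{a\wedge b}=\min(\hat a,\hat b),\qquad\widehat{a+c}=\hat a+c,\qquad\int\hat a\,d\mu=E(a).$$
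\end{definition}

In a chart, $a\leq b$ if and only if $\hat a\leq\hat b$, so $\|a-b\|=\|\hat a-\hat b\|_{L^\infty}$. By \eqref{eq_sigma} the law of $\hat b-\hat a$ is $\sigma(a,b)$. A chart is thus isometric for every $d_p$, and a subset of $\cP$ with a chart is a flat.

\begin{proposition}\label{prop_hull}
If a Chebyshev map $\rho$ on $\cP$ is exact on $S$, then $S$ lies in a set $A$, stable under $\wedge$, constants and geodesics, on which $\rho$ is a chart taking geodesics to affine segments.
\end{proposition}
\begin{proof}
By Zorn's lemma, choose $A\supset S$ maximal among the sets on which $\rho$ is exact. It is stable under constants. By Lemma \ref{lem_key} it is stable under $\wedge$ and geodesics, and $\rho(A)$ is convex. If $u,v\in A$ have the same image, then $E(u\wedge v)=E(u)=E(v)$, so $u=v$ by (E4).
\end{proof}

\subsection{Retractions.}

\begin{proposition}\label{prop_retraction}
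Let $\cB$ be an energy space, $A\subset\cB$ a set with a chart, and $u\in A$. There is a Chebyshev map on $\cB$ which is equivalent to the chart on $A$, and exact on $\{u,w\}$ for every $w\in\cB$.
\end{proposition}
\begin{proof}
\textit{The map defined by a chain.} Let $\eps>0$ and $z_0\leq z_1\leq\dots\leq z_N=z_0+\eps$ in $\cB$. The numbers $m_j=\eps^{-1}(E(z_j)-E(z_{j-1}))$ are nonnegative with sum $1$. Put
$$G_j(w)=\eps^{-1}\big(E(w\wedge z_j)-E(w\wedge z_{j-1})\big).$$
If $w\leq w'$, applying (E2) to $w\wedge z_j$ and $w'\wedge z_{j-1}$, which lie below $w'\wedge z_j$, gives $G_j(w)\leq G_j(w')$. So $\tau\mapsto G_j(w-\tau)$ is continuous and decreases from $m_j$ to $0$, reaching both values. On the disjoint union of the intervals $(0,m_j)$, with Lebesgue measure, define
$$\xi(w)(j,r)=\sup\{\tau:\ G_j(w-\tau)>r\}.$$
The map $\xi$ is increasing and commutes with constants. By telescoping and \eqref{eq_sigma}, the set $\{\xi(w)>\tau\}$ has measure
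$$\sum_jG_j(w-\tau)=\eps^{-1}\int\big(\min(x-\tau,\eps)-\min(x-\tau,0)\big)\,d\sigma(z_0,w)(x).$$
This says that
\begin{equation}\label{eq_law}
\text{the law of }\xi(w)\text{ is }\sigma(z_0,w)*\mathrm{Unif}[-\eps,0].
\end{equation}
In particular $\xi(w')-\xi(w)$ has mean $E(w')-E(w)$.

\medskip\noindent\textit{Choice of the chain.} Let $a_1,\dots,a_m\in A$. After subtracting constants, $\alpha=(\hat a_1-\hat u,\dots,\hat a_m-\hat u)$ takes values in a cube $Q=[-M,0]^m$ with $M>0$. Let $0<\eta\leq\min(1,1/(2mM))$, and let $y_1,\dots,y_N\in Q$ be $\eta$-dense in $Q$. The coefficients of $-2\eta y_j$ are nonnegative with sum at most $1$. By convexity of the chart, there are $b_j\in A$ with
$$\hat b_j-\hat u=\eta\big(|y_j|^2-2\langle y_j,\alpha\rangle\big)=\eta\big(|\alpha-y_j|^2-|\alpha|^2\big).$$
We take $\eps=\eta^3$ and
$$z_j=(b_1+\eps)\wedge\dots\wedge(b_j+\eps)\wedge b_{j+1}\wedge\dots\wedge b_N\in A.$$
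Below, implied constants depend only on $m$ and $M$. We have $\|z_j-u\|=O(\eta)$, so $\xi(u)=O(\eta)$ by \eqref{eq_law} applied to $z_0$.

The functions $\pi_j=\eps^{-1}(\hat z_j-\hat z_{j-1})$ form a partition of unity on $Y$, with $\int\pi_j\,d\mu=m_j$. Where $\pi_j>0$ we have $\hat b_j\leq\hat b_l+\eps$ for all $l$, hence $|\alpha-y_j|^2\leq2\eta^2$. In the chart,
$$G_j(a_i-\tau)=\eps^{-1}\int_{\{\pi_j>0\}}\big(\min(\hat a_i-\tau,\hat z_j)-\min(\hat a_i-\tau,\hat z_{j-1})\big)\,d\mu.$$
This equals $m_j$ for $\tau\leq y_{j,i}-C\eta$ and $0$ for $\tau\geq y_{j,i}+C\eta$. Thus $\xi(a_i)=y_{j,i}+O(\eta)$ on the $j$-th interval. Consequently, the law of $(\xi(a_i)-\xi(u))_i$ and the law of $\alpha$ can both be coupled with $\sum_jm_j\delta_{y_j}$ at distance $O(\eta)$.

\medskip\noindent\textit{Passage to the limit.} Let $\eta\to0$ and apply Lemma \ref{lem_compact}. The limit is equivalent to the chart on $\{u,a_1,\dots,a_m\}$. By \eqref{eq_sigma}, $\sigma(z_0,w)\to\sigma(u,w)$ for every $w$, so by \eqref{eq_law} the limit is exact on $\{u,w\}$. A second application of Lemma \ref{lem_compact}, along the finite subsets of $A$, concludes the proof.
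\end{proof}

The inequality in the next statement is due to Calabi--Chen \cite{cc} for K\"ahler potentials. We deduce it as one does in a building.

\begin{corollary}\label{coro_two}
Any two points of $\cP$ lie in a set with a chart, and each $d_p$ is a distance. Moreover
$$d_2(w,u_t)^2\leq(1-t)d_2(w,u_0)^2+t\,d_2(w,u_1)^2-t(1-t)d_2(u_0,u_1)^2,$$
and the affine segments of a flat are geodesics.
\end{corollary}
\begin{proof}
The set $u+\bbr$ has a chart with $Y$ a point. Proposition \ref{prop_retraction} gives $\rho$ exact on all pairs $\{u,v\}$, and Proposition \ref{prop_hull} gives the first claim. This shows that $d_p$ is symmetric and separates points. By \eqref{eq_major},
$$d_p(u,v)=\|\rho(u)-\rho(v)\|_{L^p}\leq d_p(u,w)+d_p(w,v).$$
Next apply Proposition \ref{prop_retraction} at $u_t$, with $A$ the set just obtained for $u_0,u_1$. The required inequality is an identity for the images in $L^2$. The distances $d_2(w,u_t)$ and $d_2(u_0,u_1)$ are preserved, and the other two do not increase, which proves it. Finally, if $w$ divides $[u_0,u_1]$ metrically in the ratio $t:1-t$, the right-hand side vanishes, so $w=u_t$.
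\end{proof}

\subsection{Proof of the main result.}

\begin{theorem}\label{thm_flat}
Every flat of $\cP$ admits an exact Chebyshev map, and lies in an apartment. Every apartment is stable under $\wedge$, constants and geodesics. It has a chart, whose image is closed in $L^\infty$.
\end{theorem}
\begin{proof}
Let $F$ be a flat. By Lemma \ref{lem_compact} it suffices to find an exact map on each finite subset, and we argue by induction. Assume that $w_1,\dots,w_m\in F$ admit one, and let $w\in F$. Take $A\ni w_1,\dots,w_m$ as in Proposition \ref{prop_hull}, and let $u\in F$ be the barycentre of the $w_i$ for the Hilbert structure of $F$. It is obtained by iterating geodesics, so $u\in A$ and $\hat u=\frac1m\sum_i\hat w_i$. Let $\rho$ be given by Proposition \ref{prop_retraction} for $(A,u)$. The variance identity, used in $F$ and then in $L^2$, gives
$$\frac1m\sum_id_2(w,w_i)^2=d_2(w,u)^2+\frac1m\sum_id_2(u,w_i)^2=\frac1m\sum_i\|\rho(w)-\rho(w_i)\|_{L^2}^2.$$
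Since $\rho$ is $1$-Lipschitz, equality holds term by term. So $\rho$ is exact on $\{w,w_1,\dots,w_m\}$.

By Lemma \ref{lem_compact} and Proposition \ref{prop_hull}, the union of a chain of flats is therefore contained in a flat with a chart, stable under the three operations. Hence apartments containing $F$ exist by Zorn's lemma, and have these properties by maximality.

Let $A$ be an apartment and $\hat a_j$ a Cauchy sequence in $L^\infty$. Then $a_j$ converges uniformly to some $a\in\cP$. Defects are continuous under uniform limits, so a Chebyshev map exact on $A$ is exact on $A\cup\{a\}$. By Proposition \ref{prop_hull} and maximality, $a\in A$, and then $\hat a=\lim\hat a_j$.
\end{proof}

\begin{lemma}\label{lem_connected}
For $u,v\in\cP$, the support of $\sigma(u,v)$ is an interval. It is a point only if $v-u$ is constant.
\end{lemma}
\begin{proof}
The second claim is clear in a chart. Suppose that $\sigma(u,v)$ has no mass in $(\tau_0,\tau_1)$, but has mass on both sides. Put $p_\tau=u\wedge(v-\tau)$. Then $E(p_\tau)$ is affine on $[\tau_0,\tau_1]$. As $\tau\mapsto p_\tau$ is pointwise concave and $E$ is increasing and concave, $E$ is affine on the linear segment from $p_{\tau_0}$ to $p_{\tau_1}$. So \eqref{eq_concave} is an equality for this pair, which means that $p_{\tau_1}$ maximises $w\mapsto E(w)-\int(w-p_{\tau_0})\,\MA(p_{\tau_0})$. Such a maximiser has Monge--Amp\`ere measure $\MA(p_{\tau_0})$ \cite[Theorem 4.1]{bbgz}, hence differs from $p_{\tau_0}$ by a constant \cite[Theorem A]{begz}. But in a chart, $\hat p_{\tau_0}-\hat p_{\tau_1}$ takes both values $0$ and $\tau_1-\tau_0$ with positive probability.
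\end{proof}

\begin{proposition}\label{prop_geodesic}
Let $(u_t)_{t\in I}$ be a geodesic segment, ray or line in $\cP$, with $[0,1]\subset I$. Let $J$ be the support of $\sigma=\sigma(u_0,u_1)$. For $f$ continuous and concave on $J$, with slopes in $I$, let $u^f$ be the largest $\theta$-psh function lying below all the potentials
$$u_t+\max_{x\in J}\,(f(x)-tx),\qquad t\in I.$$
Then $u^f$ belongs to every apartment containing the geodesic, and $d_p(u^f,u^g)=\|f-g\|_{L^p(\sigma)}$ for all $p$.
\end{proposition}
\begin{proof}
The geodesic is a flat. In a chart of an apartment containing it, $\hat u_t=\hat u_0+t\alpha$, where $\alpha$ has law $\sigma$. On $J$, the function $f$ is the infimum of its affine majorants with slope in $I$. By Dini's theorem, finite minima of these converge uniformly to $f$. The corresponding finite envelopes lie in the apartment, and by Theorem \ref{thm_flat} they converge uniformly to an element with chart $\hat u_0+f(\alpha)$. This element is $u^f$.
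\end{proof}

\begin{proof}[Proof of the Main Theorem]
Corollary \ref{coro_two} and Theorem \ref{thm_flat} give (1) and (2), except for the dimension. By (1), a set $u+\bbr$ is not an apartment. So each apartment contains two potentials with nonconstant difference, and is infinite-dimensional by Lemma \ref{lem_connected} and Proposition \ref{prop_geodesic}.

For (3), let $u,a_1,\dots,a_m$ lie in both apartments. For convex coefficients $t_i$, the potential $a$ with $\hat a=\sum t_i\hat a_i$ is obtained by iterating geodesics, so it is the same for both charts. Hence $\sum t_i(\hat a_i-\hat u)$ has law $\sigma(u,a)$ in both. Its moments are homogeneous polynomials in the $t_i$, and determine all the mixed moments of the bounded functions $\hat a_i-\hat u$. These functions therefore have the same joint law in both charts. The resulting isomorphism between the measure algebras they generate is the one asserted in (3).

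Finally, (4) is Proposition \ref{prop_retraction} together with \eqref{eq_major}.
\end{proof}

\section{Quantisation of apartments.}\label{sect_quant}

\subsection{Sequences of norms.}

Let $L$ be ample, with a smooth metric $h$ whose curvature $\omega$ is K\"ahler. We identify positive metrics $he^{-u}$ with $\omega$-psh functions $u$, and normalise $E(0)=0$. The set $\cP^0\subset\cP$ of continuous potentials is stable under $\wedge$ and geodesics, by uniform approximation from the smooth case \cite{chen,dr}. It satisfies (E1)--(E4), so Proposition \ref{prop_hull} holds in it.

Write $V_k=H^0(X,kL)$ and $N_k=\dim V_k$. For $u\in\cP^0$, let $\|s\|_{ku}$ and $\|s\|_{ku,\infty}$ be the $L^2(\omega^n)$ norm and the supremum of $|s|_{h^k}e^{-ku/2}$. Let $B_k(u)$ be the unit ball of the second norm. We use two results of Berman--Boucksom \cite[Lemma 3.2, Theorem A]{bb}. The two norms differ by a factor $e^{o(k)}$, uniformly on $V_k$, and
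\begin{equation}\label{eq_bb}
E_k(B_k(u))\to E(u),\qquad\text{where}\quad E_k(B):=\frac1{kN_k}\log\frac{\vol\,B}{\vol\,B_k(0)}.
\end{equation}
A section $s$ lies in $B_k(u)$ exactly when the $\omega$-psh function $k^{-1}\log|s|^2_{h^k}$ lies below $u$. Hence
\begin{equation}\label{eq_meet}
B_k(u\wedge v)=B_k(u)\cap B_k(v).
\end{equation}

Let $\cB$ be the set of sequences of balanced convex bodies $B_k\subset V_k$ with $e^{-Ck}B_k(0)\subset B_k\subset e^{Ck}B_k(0)$ for some $C$. Order it by inclusion, and let $c\in\bbr$ act by the dilations $e^{kc/2}$. Given a free ultrafilter on $\mathbb{N}$, let $E$ be the limit of $E_k$ along it.

\begin{lemma}\label{lem_balls}
$\cB$ is an energy space, and $u\mapsto(B_k(u))_k$ is an injection $\cP^0\to\cB$ preserving $\wedge$, constants and $E$.
\end{lemma}
\begin{proof}
Let $B,B'\subset B''$ be balanced convex bodies in $V_k$. The convolution $\mathbf{1}_B*\mathbf{1}_{B'}$ is even and log-concave, so it is maximal at $0$. It is supported in $2B''$. Integrating it gives
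$$\vol\,B\cdot\vol\,B'\leq4^{N_k}\,\vol(B\cap B')\cdot\vol\,B'',$$
which proves (E2). The rest follows from \eqref{eq_bb}, \eqref{eq_meet} and (E4).
\end{proof}

\subsection{Asymptotically orthogonal bases.}

For a basis $\underline s=(s_\alpha)$ of $V_k$, set
$$\Had(\underline s,u)=\frac1{kN_k}\log\frac{\prod_\alpha\|s_\alpha\|_{ku}^2}{\det(\langle s_\alpha,s_\beta\rangle_{ku})}.$$
By Hadamard's inequality this is nonnegative, and vanishes exactly for orthogonal bases. A sequence of bases $\underline s_k$ is \textit{asymptotically orthogonal} for $u$ if $\Had(\underline s_k,u)\to0$.

\begin{theorem}\label{thm_quant}
A set $S\subset\cP^0$ lies in an apartment if and only if some sequence of bases is asymptotically orthogonal for every $u\in S$.
\end{theorem}
\begin{proof}
Suppose such bases are given. On $\{1,\dots,N_k\}$, with the uniform measure, set
$$\rho_k(u)(\alpha)=-\tfrac2k\log\dist_{ku}\big(s_\alpha,\mathrm{span}(s_1,\dots,s_{\alpha-1})\big),\qquad\nu_k(u)(\alpha)=-\tfrac2k\log\|s_\alpha\|_{ku}.$$
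The product of the squared distances is the Gram determinant. So $\rho_k(u)-\nu_k(u)\geq0$ has mean $\Had(\underline s_k,u)$, and by \eqref{eq_bb} the maps $\rho_k$ satisfy the hypotheses of Lemma \ref{lem_compact} on $\cP^0$. By \eqref{eq_meet},
$$\rho_k(u\wedge v)\geq\nu_k(u\wedge v)\geq\min(\nu_k(u),\nu_k(v))-o(1).$$
Thus for $u,v\in S+\bbr$, the mean of $\min(\rho_k(u),\rho_k(v))-\rho_k(u\wedge v)$ tends to $0$. Any limit of the $\rho_k$ is therefore exact on $S$, and $S$ lies in a flat by Proposition \ref{prop_hull}.

Conversely, let $u_1,\dots,u_m\in\cP^0$ lie in an apartment $A$, and let $\eta>0$. For $c\in\bbr^m$ with $\sum c_i=0$, put $p_c=\bigwedge_i(u_i-c_i)$. There is a finite set $\Gamma$ of such $c$ with
$$\max_{c\in\Gamma}\hat p_c\geq\frac1m\sum_i\hat u_i-\eta.$$
Indeed, it suffices that $\Gamma$ be $\eta$-dense in the range of $(\hat u_i-\frac1m\sum_l\hat u_l)_i$. Let $K_k$ be the convex hull of $\bigcup_{c\in\Gamma}B_k(p_c)$. By Lemma \ref{lem_balls}, $A\cap\cP^0$ is a subset of $\cB$ with a chart. Proposition \ref{prop_retraction} gives a Chebyshev map $\rho$ on $\cB$ equivalent to this chart, and for $K=(K_k)_k$ we find
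$$E(K)=\int\rho(K)\geq\int\max_{c\in\Gamma}\rho(p_c)\geq\frac1m\sum_iE(u_i)-\eta.$$
As the ultrafilter is arbitrary,
\begin{equation}\label{eq_join}
\liminf_kE_k(K_k)\geq\frac1m\sum_iE(u_i)-\eta.
\end{equation}

As in Auerbach's lemma, choose a basis $\underline s_k=(s_\alpha)$ with determinant of maximal modulus among those contained in $\bigcup_{c\in\Gamma}B_k(p_c)$, and measure volumes in its coordinates. By Cramer's rule $K_k$ lies in the unit polydisc, so $\vol\,K_k\leq\pi^{N_k}$. If $s_\alpha\in B_k(p_c)$, then $\|s_\alpha\|^2_{ku_i,\infty}\leq e^{-kc_i}$ for each $i$, so $\prod_i\|s_\alpha\|_{ku_i,\infty}\leq1$. The $L^2$ unit ball has volume $\pi^{N_k}/N_k!$ divided by the Gram determinant, and $\log N_k=o(k)$. Hence
$$\Had(\underline s_k,u_i)=\frac1{kN_k}\Big(\log\vol\,B_k(u_i)+\sum_\alpha\log\|s_\alpha\|^2_{ku_i,\infty}\Big)+o(1).$$
Averaging over $i$, and using \eqref{eq_bb} and \eqref{eq_join},
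$$\frac1m\sum_i\Had(\underline s_k,u_i)\leq\frac1m\sum_iE_k(B_k(u_i))-E_k(K_k)+o(1)\leq\eta+o(1).$$

Finally, $S$ is separable for the uniform norm, in which $\Had(\underline s,\cdot)$ is $2$-Lipschitz. Apply the above to the first $m$ terms of a dense sequence, with $\eta=m^{-2}$, and let $m$ tend to infinity slowly enough with $k$.
\end{proof}

\section{Filtration cones and Okounkov bodies.}

In this section $\theta=\omega$ is K\"ahler and $E(0)=0$. We first identify the chart of a flat given by an explicit model.

\begin{lemma}\label{lem_model}
Let $\cC$ be a convex set of bounded functions on a probability space, stable under adding constants. Let $\iota:\cC\to\cP$ be isometric from $L^p$ to $d_p$ for all $p$. In an apartment containing its image, $f\mapsto\widehat{\iota(f)}$ is equivalent to $f\mapsto f$ or to $f\mapsto-f$.
\end{lemma}
\begin{proof}
An $L^2$ isometry of a convex set is affine. So $\widehat{\iota(f)}-\widehat{\iota(g)}=T(f-g)$, where $T$ is linear on the vector space $\bbr_+(\cC-\cC)$ and preserves all $L^p$ norms. Thus $|Th|$ and $|h|$ have the same law. In particular $|T1|=1$, and $T1$ is a constant $\pm1$ by Lemma \ref{lem_connected}. Adding a large constant to $h$, we see that $\pm Th$ has the law of $h$. By linearity, joint laws agree as well.
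\end{proof}

\subsection{The chart at a K\"ahler metric.}

For $w\in\cP$, let $(w_t)$ be the geodesic from $0$ to $w$, which is pointwise convex in $t$. Put $\dot w=\lim_{t\to0}w_t/t=\inf_{t\in(0,1]}w_t/t\leq w$. By Kiselman's minimum principle, the pointwise infimum of a geodesic segment is the rooftop envelope of its endpoints \cite{dr}. Hence
\begin{equation}\label{eq_contact}
\{\dot w\geq\tau\}=\{0\wedge(w-\tau)=0\}.
\end{equation}

\begin{lemma}\label{lem_log}
The map $w\mapsto\dot w\in L^\infty(X,\MA(0))$ is a Chebyshev map. It is a chart on every apartment containing $0$.
\end{lemma}
\begin{proof}
It is increasing and commutes with constants. We have $\int\dot w\,\MA(0)=E(w)$ for smooth K\"ahler potentials by Section \ref{subsect_spectral}. The general case follows by decreasing approximation, under which geodesics and their initial velocities decrease to those of the limit. If $0,w,w'$ lie in an apartment, its chart shows that $E(w_t\wedge w'_t)=tE(w\wedge w')$. By (E2) and \eqref{eq_concave},
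$$tE(w\wedge w')\geq tE(w)+tE(w')-\int\max(w_t,w_t')\,\MA(0).$$
Dividing by $t\to0$ gives $E(w\wedge w')\geq\int\min(\dot w,\dot w')\,\MA(0)$. So the map is exact on the apartment, and Proposition \ref{prop_hull} applies.
\end{proof}

Velocities may be discontinuous, but they have an intermediate value property. To prove it we use the following theorem of Di Nezza--Trapani \cite{dt}: if $q$ is $\omega$-psh, $f$ is smooth and $q\leq f$, then the measures $\omega_q^j\wedge\omega^{n-j}$ and $\omega_f^j\wedge\omega^{n-j}$ agree on $\{q=f\}$. Here $\omega_q=\omega+dd^cq$.

\begin{lemma}\label{lem_darboux}
Let $w\in\cP$, and let $U\subset X$ be open and connected. The essential range of $\dot w$ on $U$ is an interval.
\end{lemma}
\begin{proof}
Suppose that $\dot w\notin[\tau_1,\tau_2]$ almost everywhere on $U$, with $\tau_1<\tau_2$. Put $p_i=0\wedge(w-\tau_i)$ and $K_i=\{p_i=0\}$. By \eqref{eq_contact}, $K_1$ and $K_2$ agree in $U$ up to a null set. We must show that $\mathbf{1}_{K_2}$ is almost everywhere constant on $U$.

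The map $\tau\mapsto0\wedge(w-\tau)$ is concave and vanishes for $\tau\ll0$. So we can fix $\lambda<1$ close enough to $1$ that
$$p_1\geq\lambda p_2\qquad\text{and}\qquad\kappa:=\lambda(\tau_2-\tau_1)-(1-\lambda)\sup|p_1|>0.$$
Let $\chi\in C_c^\infty(U)$ with $0\leq\chi\leq1$, and put $q=\lambda p_2+\eps\chi$ and $G=\{p_1<q\}\subset\{\chi>0\}$. For small $\eps>0$ we have $\omega_q^n\geq c\,\omega^n$ with $c>0$ fixed.

Where $p_1=w-\tau_1$, we have $p_2\leq p_1-(\tau_2-\tau_1)$, hence $p_1-\lambda p_2\geq\kappa$. For $\eps<\kappa$ this set does not meet $G$. The comparison principle, and the inequality $\omega_{p_1}^n\leq\mathbf{1}_{K_1}\omega^n+\mathbf{1}_{\{p_1=w-\tau_1\}}\omega_w^n$ of \cite[Lemma 3.7]{ddl3}, then give
$$\int_G\omega_q^n\leq\int_G\omega_{p_1}^n\leq\int_{K_2\cap\{\chi>0\}}\omega^n.$$
Now $G$ contains $K_2\cap\{\chi>0\}$. On $K_2=\{q=\eps\chi\}$ we have $\omega_q^n=\omega_{\eps\chi}^n\geq(1-C\eps)\omega^n$. The set $G$ also contains $Z_\eps=\{\chi=1\}\cap\{-\eps<p_2<0\}$, which is disjoint from $K_2$. Therefore $Z_\eps$ has volume $O(\eps)$.

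The function $g=-p_2$ lies in $W^{1,2}$. Its Laplacian is a measure bounded above by a constant, and vanishes on $K_2$ by \cite{dt}. So $\Delta g\leq C\mathbf{1}_{\{g>0\}}$. Put $f_\eps=(1-g/\eps)_+$, and test this inequality against $\zeta^2f_\eps$, where $\zeta$ is smooth and supported in $\{\chi=1\}$. We obtain
$$\eps\int\big(|\nabla(\zeta f_\eps)|^2-f_\eps^2|\nabla\zeta|^2\big)\,\omega^n\leq C\int_{Z_\eps}\zeta^2\,\omega^n=O(\eps).$$
Thus $f_\eps$ is bounded in $W^{1,2}_{\mathrm{loc}}(U)$. Its limit $\mathbf{1}_{K_2}$ belongs to this space, and is therefore constant.
\end{proof}

\subsection{Filtration cones.}

We use two properties of a filtration cone $\{\phi^f\}$. Let $\sigma_\cF$ be the Duistermaat--Heckman measure, normalised to have mass $1$. First, $d_p(\phi^f,\phi^g)=\|f-g\|_{L^p(\sigma_\cF)}$ for all $p$ \cite[Main Theorem]{rwn}. Second, the support of $\sigma_\cF$ is an interval $[a,b]$, and $b$ is its only possible atom \cite[Corollary 5.4]{bhj}.

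\begin{theorem}\label{thm_question}
Let $\omega$ be a K\"ahler form which is the curvature of a metric on $L$. The smooth K\"ahler potentials $v$ such that no filtration cone contains both $0$ and $v$ are uniformly dense in $\cP^0$.
\end{theorem}
\begin{proof}
\textit{The construction.} Smooth K\"ahler potentials $w$ are dense in $\cP^0$. Taking a regularised maximum with a constant slightly above $\min w$, we may assume that $w$ equals its minimum on a coordinate ball $W$. Filtration cones are stable under constants, so we may take this minimum to be $0$.

Choose disjoint open balls $U_1,U_2,U_3\subset W$. Let $\chi_i$ be smooth, with values in $[0,1]$, supported in a closed ball $B_i\subset U_i$ and equal to $1$ on an open ball $U_i'$. The set $U_0=W\setminus\bigcup B_i$ is connected. For small $c_i>0$, the functions
$$v_i=-c_i\chi_i,\qquad v=w+v_1+v_2+v_3$$
are K\"ahler potentials. We have $-c_i\leq\dot v_i\leq v_i$, so $\dot v_i=-c_i$ on $U_i'$. A measure has countably many atoms, so we can choose $c_3>c_2>c_1$ successively, as small as we like, in such a way that $\{\dot v_j=-c_i\}$ is a null set whenever $i\neq j$.

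For $\tau\leq0$, the function $q_i=0\wedge(v_i-\tau)$ lies between $v_i$ and $0$, so it is supported in $B_i$. Hence $\sum q_i$ is $\omega$-psh, and lies below $\min(0,v-\tau)$. Conversely $0\wedge(v-\tau)\leq q_i$ for each $i$. So $0\wedge(v-\tau)=\sum q_i$. As $\dot v\leq v\leq0$ on $W$, \eqref{eq_contact} gives $\dot v=\dot v_i$ on $U_i$ and $\dot v=0$ on $U_0$.

\medskip\noindent\textit{The obstruction.} Suppose that $0=\phi^f$ and $v=\phi^g$ in a filtration cone. The cone also contains $y=\phi^{f-x}$, where $x$ is the identity function of $[a,b]$. By Lemmas \ref{lem_model} and \ref{lem_log}, $(\dot v,\dot y)$ has the law of $\pm(g-f,-x)$ under $\sigma_\cF$. So $H=\mp\dot y$ has law $\sigma_\cF$, and
$$\dot v=h(H)\ \text{ almost everywhere},\qquad h=\pm(g-f).$$
As $\dot v$ is not constant, $a<b$. After changing its value at $a$, the function $h$ is continuous on $[a,b]$.

By Lemma \ref{lem_darboux}, the essential ranges $J_0,J_1,J_2,J_3$ of $H$ on $U_0,U_1',U_2',U_3'$ are compact intervals. They are disjoint, since $h$ takes on them the distinct constant values $0,-c_1,-c_2,-c_3$. Two of the last three lie on the same side of $J_0$, say with $J_i$ between $J_0$ and $J_j$. Then $J_i\subset(a,b)$ has positive measure and contains no atom, so it has nonempty interior.

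The essential range of $H$ on $U_j$ is an interval, again by Lemma \ref{lem_darboux}. It contains $J_j$, and it meets $J_0$ because $U_j$ meets $U_0$. It therefore contains $J_i$. So $\dot v_j=-c_i$ on a subset of $U_j$ of positive measure, contrary to our choice.
\end{proof}

\subsection{Okounkov bodies.}

Let $\Delta\subset\bbr^n$ be compact and convex with nonempty interior, endowed with its normalised Lebesgue measure. A compact convex set $K$ is a \textit{summand} of $\Delta$ if $K+K'=\Delta$ for some compact convex $K'$. Let $r(\Delta)$ be the dimension of the space spanned by the support functions $h_K$ of the summands, modulo linear functions.

The next proof uses the Legendre transform of a complete flat, which for geodesic lines was studied in \cite{dm}. We write $\langle T\rangle$ for the non-pluripolar part of a closed positive $(1,1)$-current $T$. It is closed and additive in $T$, and $T-\langle T\rangle$ is a positive current carried by a pluripolar set \cite{begz}.

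\begin{theorem}\label{thm_body}
If the bounded convex functions on $\Delta$ embed in $\cP$ isometrically for all $p$, then $r(\Delta)\leq h^{1,1}(X)$.
\end{theorem}
\begin{proof}
We may assume $0\in\Delta$. Applying Lemma \ref{lem_model} to the images of the linear functions, we find potentials $w_s$, $s\in\bbr^n$, in an apartment $A$, with $\hat w_s=\hat w_0+\langle s,\xi\rangle$ and $\xi$ uniformly distributed on $\Delta$.

\medskip\noindent\textit{The Legendre transform.} Put $\psi_y=\inf_s(w_s-\langle s,y\rangle)$, which is concave in $y$. Minimise first over $[-t,t]^n$, one coordinate at a time. At each step the chart is affine in that coordinate, so we take the infimum of a geodesic, which is a rooftop envelope. The result is the element of $A$ with chart $\hat w_0-t\sum_i|\xi_i-y_i|$.

For $a\in A$ we have $\sup_X(a-w_0)=\operatorname{ess\,sup}(\hat a-\hat w_0)$. Letting $t\to\infty$, we see that $\psi_y\equiv-\infty$ for $y\notin\Delta$, and that for $y\in\Delta$ the function $\psi_y$ is $\omega$-psh, with $\sup_X\psi_y$ uniformly bounded. Since $w_s$ is convex in $s$, Legendre duality gives $w_0=\sup_{y\in\Delta}\psi_y$.

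\medskip\noindent\textit{A mass bound.} Let $K\subset\Delta$ be compact and convex, and let $\psi$ be $\omega$-psh. Writing $\sup^*$ for the regularised supremum, we claim that
\begin{equation}\label{eq_mass}
\psi\leq{\sup_{y\in K}}^*\psi_y+O(1)\quad\Longrightarrow\quad\int_X\MA(\psi)\leq\frac{\vol\,K}{\vol\,\Delta}.
\end{equation}
The finite envelopes of the potentials $w_s-\min_{y\in K}\langle s,y\rangle$, $|s|\leq t$, converge uniformly to the element $\ell_t\in A$ with chart $\hat w_0-t\,\dist(\xi,K)$. We have $\ell_t\geq\psi_y$ for $y\in K$, so the decreasing limit $\ell_\infty$ is less singular than $\psi$. By \eqref{eq_concave}, for $C>0$,
$$\int(\ell_t-w_0+C)_+\,\MA(\ell_t)\leq E(\ell_t)-E(\ell_t\wedge(w_0-C))=\int(C-t\,\dist(\xi,K))_+\,d\mu.$$
By plurifine locality we may replace $\ell_t$ by $\max(\ell_t,w_0-C)$ on the left, and then let $t\to\infty$ by Bedford--Taylor continuity. Dividing by $C\to\infty$ gives $\int\MA(\ell_\infty)\leq\vol\,K/\vol\,\Delta$. A more singular potential has smaller mass \cite{wnmono}, and \eqref{eq_mass} follows.

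\medskip\noindent\textit{The transform is affine.} Let $y\in\Delta$ and $T_y=\omega+dd^c\psi_y$. By concavity, $\frac12(\psi_y+w_0)$ lies below the supremum of the $\psi_{y'}$ over $y'\in\frac12(y+\Delta)$. As $w_0$ is bounded, \eqref{eq_mass} gives
$$\int\langle(T_y+\omega)^n\rangle\leq\int\omega^n.$$
Expanding the non-pluripolar product, we get $\langle T_y\rangle\wedge\omega^{n-1}=0$, so $\langle T_y\rangle=0$.

Hence, in any holomorphic coordinates, the Laplacian of the nonnegative function $\psi_{(1-\lambda)y+\lambda y'}-(1-\lambda)\psi_y-\lambda\psi_{y'}$ is a measure carried by a polar set. Such a function is superharmonic, by the inverse maximum principle \cite[Theorem 3]{dp}. As $X$ is compact, it is constant. So $\tilde\psi_y=\psi_y-\int\psi_y\,\MA(0)$ is affine in $y\in\Delta$, and differs from $\psi_y$ by a uniformly bounded constant.

For compact convex $K\subset\Delta$, put $\psi_K=\sup^*_{y\in K}\tilde\psi_y$ and $S_K=\langle\omega+dd^c\psi_K\rangle$. Both are affine under Minkowski convex combinations. Moreover $S_{\{0\}}=0$, and $\psi_\Delta$ is bounded. If $K,K'\subset\Delta$ and $K+K'=\Delta$, it follows that $S_K+S_{K'}=\omega+dd^c\psi_\Delta$. Both currents then have bounded potentials, so by \eqref{eq_mass} their classes satisfy
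\begin{equation}\label{eq_class}
[S_K]+[S_{K'}]=[\omega],\qquad\frac{[S_K]^n}{[\omega]^n}\leq\int\MA(\psi_K)\leq\frac{\vol\,K}{\vol\,\Delta}.
\end{equation}

\medskip\noindent\textit{Conclusion.} Suppose that $r(\Delta)\geq m>h^{1,1}(X)$. The functions $h_K-h_{K'}=2h_K-h_\Delta$ span the same space as the $h_K$. So there are decompositions $\Delta=K_i+K_i'$, $1\leq i\leq m$, with the $h_{K_i}-h_{K'_i}$ independent modulo linear functions. After translation, $K_i$ and $K_i'$ contain $0$, hence lie in $\Delta$. For $t\in[-1,1]^m$ put
$$K(t)=\frac1m\sum_i\Big(\frac{1+t_i}2K_i+\frac{1-t_i}2K_i'\Big)\subset\Delta,$$
so that $K(t)+K(-t)=\Delta$. The map $t\mapsto[S_{K(t)}]-\frac12[\omega]\in H^{1,1}(X,\bbr)$ is linear, so it vanishes at some $t\neq0$. By \eqref{eq_class}, $K(t)$ and $K(-t)$ both have volume at least $2^{-n}\vol\,\Delta$. This is the equality case of the Brunn--Minkowski inequality, so they are translates of each other. Thus $\sum t_i(h_{K_i}-h_{K_i'})$ is linear, a contradiction.
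\end{proof}

A polygon with $m$ edges has $r(\Delta)=m-2$, as one sees by moving the edges of $\frac12\Delta$ parallel to themselves. The bound is thus attained by the polygons of smooth toric surfaces.

\begin{example}\label{ex_pentagon}
Let $X$ be the blow-up of $\mathbb{P}^2$ at a point, with exceptional curve $D$ and hyperplane class $H$. Then $h^{1,1}(X)=2$, and $L=2H-D$ is ample. Let $C\in|3H-2D|$ be the strict transform of an irreducible cubic with a node at that point. It is smooth, and meets $D$ transversally at two points. Let $x$ be one of them.

The class $L-tC$ is pseudoeffective for $t\leq2/3$. For $0\leq t\leq 2/3$, its Zariski decomposition $P_t+N_t$ has $N_t=(2t-1)_+D$ and $P_t\cdot C=\min(4-5t,6-9t)$. By \cite[Theorem 6.4]{lm}, the slice over $t$ of the Okounkov body of the flag $(C,x)$ is the segment starting at $\mathrm{ord}_x(N_t|_C)$ of length $P_t\cdot C$. This body is the pentagon with vertices
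$$(0,0),\quad(\tfrac12,0),\quad(\tfrac23,\tfrac13),\quad(\tfrac12,\tfrac32),\quad(0,4).$$
Here $r(\Delta)=3$, so its bounded convex functions do not embed in $\cP$ isometrically for all $p$.
\end{example}

\subsection{Discussion and open questions.}\,

\bsni\textbf{Other spaces of potentials.} Apart from the closedness of the chart, Theorem \ref{thm_flat} and the results leading to it use only (E1)--(E4). They therefore apply to any energy space with geodesics satisfying (E3) and (E4), and spaces of non-Archimedean metrics are natural candidates. We have not treated flats containing unbounded potentials of finite energy, nor the version of Theorem D for filtrations.

\bsni\textbf{Classification of apartments.} By Lemma \ref{lem_log}, an apartment through a K\"ahler metric is a convex set of Hamiltonians on $(X,\omega)$. Donaldson's picture \cite{donaldson} suggests that they commute in a weak sense. It would be interesting to read the apartments containing a geodesic from the dynamics of its velocity, and to know which convex bodies occur in Theorem \ref{thm_body}.

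\bsni\textbf{An ambient building.} For an ample line bundle, Lemma \ref{lem_balls} places $\cP^0$ inside a space of sequences of norms, where geodesics can be prolonged. No such ambient space enters our proof of the Main Theorem.

\bsni\textbf{Question.} In an arbitrary K\"ahler class, is every finite subset of $(\cP,d_p)$ a limit of finite sets of Hermitian norms, with suitably rescaled distances?

\begin{thebibliography}{DDNL18b}

\bibitem[BB10]{bb} R.~Berman and S.~Boucksom. Growth of balls of holomorphic sections and energy at equilibrium. {\em Invent. Math.}, 181:337--394, 2010.

\bibitem[BBGZ13]{bbgz} R.~Berman, S.~Boucksom, V.~Guedj, and A.~Zeriahi. A variational approach to complex Monge--Amp\`ere equations. {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 117:179--245, 2013.

\bibitem[BEGZ10]{begz} S.~Boucksom, P.~Eyssidieux, V.~Guedj, and A.~Zeriahi. Monge--Amp\`ere equations in big cohomology classes. {\em Acta Math.}, 205:199--262, 2010.

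\bibitem[Ber18]{berndtsson} B.~Berndtsson. Probability measures associated to geodesics in the space of K\"ahler metrics. In {\em Algebraic and analytic microlocal analysis}, pages 395--419. Springer, 2018.

\bibitem[BHJ17]{bhj} S.~Boucksom, T.~Hisamoto, and M.~Jonsson. Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs. {\em Ann. Inst. Fourier}, 67:743--841, 2017.

\bibitem[CC02]{cc} E.~Calabi and X.~Chen. The space of K\"ahler metrics II. {\em J. Differential Geom.}, 61:173--193, 2002.

\bibitem[Che00]{chen} X.~Chen. The space of K\"ahler metrics. {\em J. Differential Geom.}, 56:189--234, 2000.

\bibitem[Cod19]{codogni} G.~Codogni. Tits buildings and K-stability. {\em Proc. Edinb. Math. Soc.}, 62:799--815, 2019.

\bibitem[CS12]{chensun} X.~Chen and S.~Sun. Space of K\"ahler metrics (V): K\"ahler quantization. In {\em Metric and differential geometry}, Progr. Math. 297, pages 19--41. Birkh\"auser, 2012.

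\bibitem[Dar15]{darvas} T.~Darvas. The Mabuchi geometry of finite energy classes. {\em Adv. Math.}, 285:182--219, 2015.

\bibitem[DDNL18a]{ddl1} T.~Darvas, E.~Di Nezza, and C.~H. Lu. On the singularity type of full mass currents in big cohomology classes. {\em Compos. Math.}, 154:380--409, 2018.

\bibitem[DDNL18b]{ddl2} T.~Darvas, E.~Di Nezza, and C.~H. Lu. $L^1$ metric geometry of big cohomology classes. {\em Ann. Inst. Fourier}, 68:3053--3086, 2018.

\bibitem[DDNL18c]{ddl3} T.~Darvas, E.~Di Nezza, and C.~H. Lu. Monotonicity of nonpluripolar products and complex Monge--Amp\`ere equations with prescribed singularity. {\em Anal. PDE}, 11:2049--2087, 2018.

\bibitem[DM26]{dm} T.~Darvas and N.~McCleerey. Lines in the space of K\"ahler metrics. {\em Math. Ann.}, 396, 2026.

\bibitem[DNT21]{dt} E.~Di Nezza and S.~Trapani. Monge--Amp\`ere measures on contact sets. {\em Math. Res. Lett.}, 28, 2021. arXiv:1912.12720.

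\bibitem[Don99]{donaldson} S.~K. Donaldson. Symmetric spaces, K\"ahler geometry and Hamiltonian dynamics. In {\em Northern California Symplectic Geometry Seminar}, pages 13--33. Amer. Math. Soc., 1999.

\bibitem[DP04]{dp} L.~Dupaigne and A.~C. Ponce. Singularities of positive supersolutions in elliptic PDEs. {\em Selecta Math.}, 10:341--358, 2004.

\bibitem[DR16]{dr} T.~Darvas and Y.~A. Rubinstein. Kiselman's principle, the Dirichlet problem for the Monge--Amp\`ere equation, and rooftop obstacle problems. {\em J. Math. Soc. Japan}, 68:773--796, 2016.

\bibitem[Edm70]{edmonds} J.~Edmonds. Submodular functions, matroids, and certain polyhedra. In {\em Combinatorial structures and their applications}, pages 69--87. Gordon and Breach, 1970.

\bibitem[Hir19]{hirai2} H.~Hirai. Uniform semimodular lattices and valuated matroids. {\em J. Combin. Theory Ser. A}, 165, 2019. arXiv:1802.08809.

\bibitem[Hir20]{hirai1} H.~Hirai. Uniform modular lattices and affine buildings. {\em Adv. Geom.}, 20, 2020. arXiv:1801.00240.

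\bibitem[JR24]{jr} C.~Jin and Y.~A. Rubinstein. Chebyshev potentials, Fubini--Study metrics, and geometry of the space of K\"ahler metrics. {\em Bull. Lond. Math. Soc.}, 56, 2024.

\bibitem[LM09]{lm} R.~Lazarsfeld and M.~Musta\c{t}\u{a}. Convex bodies associated to linear series. {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 42:783--835, 2009.

\bibitem[Mab87]{mabuchi} T.~Mabuchi. Some symplectic geometry on compact K\"ahler manifolds I. {\em Osaka J. Math.}, 24:227--252, 1987.

\bibitem[Par00]{parreau} A.~Parreau. Immeubles affines: construction par les normes et \'etude des isom\'etries. {\em Contemp. Math.}, 262:263--302, 2000.

\bibitem[Reb26]{reboulet} R.~Reboulet. Toric flats in spaces of filtrations on section rings. arXiv:2612.33398, 2026.

\bibitem[RWN25]{rwn} R.~Reboulet and D.~Witt Nystr\"om. Infinite-dimensional flats in the space of positive metrics on an ample line bundle. {\em Int. Math. Res. Not.}, 2025(22):rnaf342, 2025.

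\bibitem[WN14]{wn} D.~Witt Nystr\"om. Transforming metrics on a line bundle to the Okounkov body. {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 47:1111--1161, 2014.

\bibitem[WN19]{wnmono} D.~Witt Nystr\"om. Monotonicity of non-pluripolar Monge--Amp\`ere masses. {\em Indiana Univ. Math. J.}, 68:579--591, 2019.

\end{thebibliography}

\end{document}
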